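\documentclass[11pt]{report}

\usepackage{amsmath,amsfonts,amssymb,latexsym}
\usepackage{hyperref}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\G}{\Gamma}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pf}{\noindent\textbf{Proof.}\hspace{.2cm}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\pagenumbering{roman}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\\ \ \\
\textbf{MAXIMALLY UNIPOTENT VECTOR-VALUED}\\
\textbf{MODULAR FORMS WITH GOOD REDUCTION}
\end{center}\medskip

\noindent We classify, in every dimension, the irreducible vector-valued modular forms on
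congruence subgroups which have maximally unipotent monodromy at a cusp and good reduction at
every prime. Good reduction means that the logarithmic $q$-expansions converge on the $p$-adic open
unit disk. The representation is always a symmetric power of the standard one, twisted by a
congruence character. This proves the Bombieri--Dwork conjecture for the corresponding
differential equations, however many accessory parameters they have. The result holds with a gap:
any representation which is not a finite twist of a symmetric power forces a definite amount of
bad reduction. We also show that every maximal degeneration in a smooth projective family over an
integral modular curve comes from a symmetric power of the universal elliptic curve.

\tableofcontents

\chapter{Introduction}
\pagenumbering{arabic}

A vector-valued modular form is a column of holomorphic functions on the upper half-plane whose
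span is preserved by the slash action of $\G=SL(2,\bb{Z})$, or of a congruence subgroup. Such a
span is the solution space of a linear differential equation on a modular curve, and any
representation $\rho$ of the group can occur as the monodromy. The subject therefore contains much
more than the classical theory. A basic problem is to find arithmetic conditions which single out
the classical objects inside it.\medskip

Building on Mason's theory of modular linear differential equations (MLDEs) \cite{M}, Marks
\cite{Ma} gave explicit bases for the modules of vector-valued modular forms attached to
irreducible representations of dimension less than six; see also \cite{MM}. That work relies on
two features of its setting:

\begin{enumerate}
\item The objects are rigid. An MLDE of order less than six is determined by its indicial roots,
and the representation is nearly determined by the eigenvalues of $\rho(T)$ \cite{TW}.
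\item The matrix $\rho(T)$ is unitarizable, so that no logarithms appear in the $q$-expansions.
Logarithmic forms were studied by Knopp and Mason \cite{KM}.
\end{enumerate}

From order six onward an MLDE has accessory parameters, about $d^2/12$ of them in order $d$. The
Bombieri--Dwork conjecture (see \cite{An}) predicts which values of these parameters are
arithmetic. It says that an equation whose solutions have sufficiently large $p$-adic radii of
convergence, on average over $p$, should come from the periods of a family of algebraic varieties.
The known results closest to ours are the following.

\begin{enumerate}
\item Katz \cite{Ka} proved that rigid equations with quasi-unipotent local monodromy come from
geometry. With even one accessory parameter the problem changes character; for the second order
case see Beukers \cite{Be}.
\item Calegari, Dimitrov and Tang \cite{CDT} proved the unbounded denominators conjecture, along
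with Mason's vector-valued version for semisimple $\rho(T)$: forms with integer coefficients are
congruence forms. They also asked what happens for logarithmic forms. Guo \cite{Gu} has given a
quantitative version of their theorem for scalar forms.
\item Wang, Yi and Zhang \cite{WYZ} showed that the denominators of one particular Eichler
integral, $\sum\tau(n)q^n/n$, grow exponentially.
\end{enumerate}

Here we drop both rigidity and unitarizability. We work in arbitrary dimension, in the case where
the monodromy at the cusp is a single unipotent Jordan block. We make no integrality hypothesis
and assume no Frobenius structure. Instead we attach to a form $F$ with algebraic coefficients its
\emph{defect} $\delta(F)$, a weighted sum of the numbers $\log(1/R_v)$, where $R_v\leq1$ is the
radius of convergence at the finite place $v$. Finiteness of $\delta(F)$ is the hypothesis of the
Bombieri--Dwork conjecture, and $\delta(F)=0$ means good reduction everywhere.
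Chapter~\ref{ch:main} establishes the following.

\begin{enumerate}
\item Let $\rho$ be irreducible of dimension $d$ and maximally unipotent. Then $\delta(F)=0$ if
and only if $\rho\cong\chi\otimes\Sym^{d-1}$ for a congruence character $\chi$. Moreover
$\delta(F)\geq c\,(Nd)^{-25}$ unless $\rho$ is a finite twist of $\Sym^{d-1}$. Here $N$ is the
level and $c>0$ is absolute (Theorem~\ref{thm:main}).
\item Among all MLDEs of order $d$ whose indicial roots vanish, exactly one has good reduction
everywhere, namely $(q\,d/dq)^df=0$ (Corollary~\ref{cor:bol}).
\item Consider a smooth projective family over an integral modular curve. If the logarithm $\nn$
of the monodromy on $H_w$ at a cusp has $\nn^w\neq0$, then all of $\nn^w$ is accounted for by
copies of $\Sym^w$ (Theorem~\ref{thm:fam}). In particular, the universal elliptic curve is, up to
isogeny, the only geometrically simple abelian scheme over such a curve which degenerates at a
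cusp (Corollary~\ref{cor:ab}).
\end{enumerate}

We do not prove the Bombieri--Dwork conjecture in general, even in order two. Equations of large
defect are untouched, and so are forms whose monodromy at the cusps is not maximal.\medskip

The proof has two parts. The first converts convergence of all the solutions into integrality of
one of them. Bounds of this kind go back to Dwork, and we derive the uniform version that we need
from a theorem of Dwork and Robba \cite{DR}. The second is an arithmetic holonomy bound, modeled
on those of \cite{CDT,CDT2}. It uses a determinant of Fourier coefficients, as in Bost's slope
method \cite{Bo} and in \cite{CDT2,WYZ}. In \cite{CDT} the decisive gain comes from cusps at which
the monodromy has finite order. We obtain a similar gain from a unipotent cusp, by polynomial
interpolation along a horocycle. For families, the integral solution is a diagonal, as in the
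work of Christol and Andr\'e \cite[Ch.\ IX]{An}.

\section{Notation}

The variable $z$ ranges over the upper half-plane $\bb{H}$, and $q=e^{2\pi iz}$. The symbols
$\eta,\Delta,j,E_k$ and $T$ have their usual meanings. We write $\Sym^n$ for the $n$th symmetric
power of the standard representation of $SL(2,\bb{C})$, or for its restriction to a subgroup.

The letter $K$ denotes a number field in $\bb{C}$, with ring of integers $O_K$. For a finite place
$v$ above $p$ we normalize $|p|_v=1/p$ and put $n_v=[K_v:\bb{Q}_p]/[K:\bb{Q}]$. The Gauss norm of
$f=\sum a_nt^n$ is $|f|_{v,r}=\sup|a_n|_vr^n$, and we omit $v$ when it is fixed. ``Almost all''
means all but finitely many.

\chapter{Background}

\section{Modular functions of level $N$}\label{sec:mf}

Fix a positive integer $N$ divisible by 12, and put
$$t=q^{1/N},\qquad \ell=\log t=2\pi iz/N,\qquad \vartheta=t\frac{d}{dt}.$$
Let $\mc{O}$ be the ring of modular functions for $\G(N)$ which are holomorphic in $\bb{H}$, and
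let $\mc{F}$ be its field of fractions. Thus $\mc{O}$ is the coordinate ring of the smooth affine
curve $Y(N)=\G(N)\backslash\bb{H}$.

The ring $\mc{O}$ is spanned over $\bb{C}$ by elements of $\bb{Z}((t))$ \cite[Th.\ 3.52]{Sh}, so
it is stable under the action of $\Aut(\bb{C})$ on coefficients. A linear system over $K$ which is
solvable over $\bb{C}$ is solvable over $K$. It follows that elements of $\mc{O}\cap K((t))$ have
bounded denominators, and that each element of $\mc{F}\cap K((t))$ is a quotient of two of these.

The function $\psi=\eta^2$ has weight one for $\G(N)$, has no zeros in $\bb{H}$, and is a unit of
$\bb{Z}((t))$. Hence the derivation
$$\partial=\psi^{-2}\vartheta$$
commutes with the substitutions $f\mapsto f\circ\gamma$, $\gamma\in\G(N)$, and preserves $\mc{O}$.
We put
$$\psi_1=\partial\psi=\frac{N}{12}\,\frac{E_2}{\psi}\in\bb{Z}((t)).$$
Since $E_2,E_4,E_6$ are algebraically independent \cite{Mah}, so are $j,\psi,\psi_1$. The matrix
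\begin{equation}\label{eq:P}
\Psi=\begin{pmatrix}z\psi&\partial(z\psi)\\ \psi&\psi_1\end{pmatrix}
\end{equation}
has constant nonzero determinant, and $\Psi\circ\gamma=\gamma\Psi$ for $\gamma\in\G(N)$.

\section{Vector-valued modular forms}

\begin{defn}
Let $\G(N)\leq G\leq\G$, let $\rho:G\rightarrow GL(d,\bb{C})$ be a representation, and let
$k\in\bb{Z}$. A holomorphic map $F:\bb{H}\rightarrow\bb{C}^d$ is a \textbf{vector-valued modular
form} of weight $k$ for $\rho$ if $F|_k\gamma=\rho(\gamma)F$ for all $\gamma\in G$, and if for each
$\gamma\in\G$ the function $F|_k\gamma$ grows at most exponentially as $\im z\rightarrow\infty$ in
vertical strips. We write $V_F$ for the span of the components of $F$.
\end{defn}

Poles at the cusps are therefore allowed. Dividing $F$ by $\psi^k$ produces a form of weight zero
with the same representation of $\G(N)$.

Suppose $(\rho(T^N)-1)^{w+1}=0$. Then each element of $V_F$ is a polynomial in $\ell$ of degree at
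most $w$, whose coefficients are Laurent series in $t$ which converge for $0<|t|<1$ \cite{KM}. In
this case we say that $F$ has \textbf{depth} at most $w$. The matrix $T^N$ acts on $V_F$ as
$\exp(2\pi i\,d/d\ell)$, where $d/d\ell$ treats $t$ as a constant. In particular $V_F$ is stable
under $d/d\ell$.

\begin{defn}
The representation $\rho$ is \textbf{maximally unipotent} if $\rho(T^N)$ is unipotent with a
single Jordan block.
\end{defn}

If $\rho$ is irreducible and maximally unipotent, then its restriction to $\G(N)$ is again
irreducible. Indeed, the restriction is semisimple by Clifford's theorem, and it is
indecomposable.

\section{Good reduction}

\begin{defn}
A form $F$ of finite depth is \textbf{defined over} $K$ if $V_F$ has a basis in $K((t))[\ell]$.
For a finite place $v$, let $R_v$ be the largest $R\leq1$ such that all Laurent series in such a
basis converge for $0<|t|_v<R$. We say $F$ has \textbf{good reduction} at $v$ if $R_v=1$. The
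\textbf{defect} of $F$ is
$$\delta(F)=\sum_vn_v\log(1/R_v)\in[0,\infty].$$
\end{defn}

The defect does not depend on the basis or on $K$, and it is unchanged on dividing $F$ by
$\psi^k$. The disk $|t|_v<1$ is the residue disk of the cusp, so $\delta(F)$ is a form of
Bombieri's global radius \cite[Ch.\ IV]{An}. Lemma~\ref{lem:good} below shows that smooth
projective families have good reduction in this sense.

A radius of convergence says nothing about any individual coefficient, so we also need a stronger
notion.

\begin{defn}\label{defn:int}
A series $y\in K((t))$ is \textbf{$\delta$-integral} if there are numbers $0<r_v\leq1$ and
$C_v\geq1$, one pair for each finite place, such that
$$|y|_{v,r_v}\leq C_v,\qquad\sum_vn_v\log C_v<\infty,\qquad\sum_vn_v\log(1/r_v)\leq\delta.$$
\end{defn}

\chapter{Differential Equations and Fourier Coefficients}

Throughout this chapter, $F$ is a form of weight zero for $\G(N)$, of finite depth, with $d$
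linearly independent components.

\section{The modular Wronskian}

We let $\Aut(\bb{C})$ act on $\bb{C}((t))[\ell]$ through the coefficients. This action commutes
with $\vartheta$ and $\partial$.

\begin{lem}\label{lem:ode}
The following hold:
\begin{enumerate}
\item[i)] $V_F$ is the solution space of an equation
$\partial^df+g_1\partial^{d-1}f+\cdots+g_df=0$ with $g_i\in\mc{F}$.
\item[ii)] For $\sigma\in\Aut(\bb{C})$, the Laurent series occurring in $V_F^\sigma$ converge for
$0<|t|<1$, and the resulting space of functions on $\bb{H}$ is stable under $\G(N)$.
\end{enumerate}
\end{lem}

\pf Each determinant $\det(\partial^{i_1}F,\ldots,\partial^{i_d}F)$ is holomorphic in $\bb{H}$,
transforms by $\det\rho$, and grows at most exponentially at the cusps. Near a cusp it is
therefore a complex power of the local parameter times a meromorphic function. So the quotients of
these determinants lie in $\mc{F}$, and the Wronskian
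$W_\partial=\det(F,\partial F,\ldots,\partial^{d-1}F)\neq0$ has finitely many zeros on $Y(N)$.
Cramer's rule gives $i)$.

Choose a nonzero $h\in\mc{O}$ which vanishes on $Y(N)$ to at least the order of $W_\partial$. By
Cramer's rule again, every $\partial^nF$ lies in the finitely generated module
$h^{-1}\sum_{i<d}\mc{O}\,\partial^iF$. As $\mc{O}$ is Noetherian, the components of $F$ satisfy a
second equation, possibly of higher order, which is monic with coefficients in $\mc{O}$.

Rewrite the equation of $i)$ as a monic equation in $\vartheta$. Its coefficients lie in
$\mc{F}[\psi^{\pm1},\psi_1]$, and by Fuchs' criterion they are holomorphic at $t=0$. Both
properties survive the application of $\sigma$. The conjugate equation is therefore regular
singular at $t=0$, and its formal solutions $V_F^\sigma$ converge for small $t$. They satisfy the
conjugate of the second equation, which has no singularities in $\bb{H}$, so they extend
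holomorphically to $\bb{H}$.

The coefficients of the powers of $\ell$ in an element of $V_F^\sigma$ are combinations, over
$\bb{C}[\ell]$, of its derivatives with respect to $d/d\ell$. These derivatives lie in
$V_F^\sigma$, so the coefficients converge for $0<|t|<1$. Finally, $V_F^\sigma$ is the full
solution space of an equation with coefficients in $\mc{F}$, so it is stable under $\G(N)$.\qed

\section{The holomorphic solution}

Suppose now that $\rho$ is maximally unipotent and that $F$ is defined over $K$. Then $V_F$ has a
basis
\begin{equation}\label{eq:basis}
f_i=\sum_{l=0}^iu_{i-l}\,\frac{\ell^l}{l!}\qquad(0\leq i<d),
\end{equation}
with $u_i\in K((t))$ and $u_0\neq0$. Let $W$ be the Wronskian of $f_0,\ldots,f_{d-1}$ with respect
to $\vartheta$, and $W_1$ that of $f_0,\ldots,f_{d-2}$ (so $W_1=1$ if $d=1$). Since
$df_i/d\ell=f_{i-1}$, neither Wronskian involves $\ell$. Both are nonzero elements of $K((t))$.

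We use the following result; see \cite{DR} or \cite[Ch.\ IV]{DGS}.

\begin{thm}[Dwork and Robba]\label{thm:dr}
Let $h_1,\ldots,h_d$ be linearly independent analytic functions on an open disk of radius $r$,
over a complete extension of $\bb{Q}_p$. For $n\geq d$, define meromorphic functions $g_{n,i}$ by
requiring that $h^{(n)}/n!=\sum_{i<d}g_{n,i}h^{(i)}$ for $h=h_1,\ldots,h_d$. Then on a concentric
circle of radius $r'<r$, the Gauss norm of $g_{n,i}$ is at most
$(r')^{i-n}p^{(d-1)[\log_pn]}$.\qed
\end{thm}

\begin{lem}\label{lem:padic}
If $v$ lies above a prime $p\geq d$, then $|u_0|_r\,|W_1|_r\leq|W|_r$ for $0<r<R_v$.
\end{lem}

\pf The case $d=1$ is trivial, so put $w=d-1\geq1$. Multiplying all the $f_i$ by a power of $t$
does not affect the inequality. We may thus assume that the $u_i=\sum_{m\geq0}u_{i,m}t^m$ are power
series.

Let $W^{(n)}$ be the determinant obtained from $W$ by replacing its last row
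$(\vartheta^wf_i)_i$ with $\big(\binom{\vartheta}{n}f_i\big)_i$. It too is free of $\ell$. Choose a
generic point $t_0$ with $|t_0|=r$. This is a point, in an extension field, such that each series
over $K_v$ which converges on $|t|=r$ has constant absolute value $|\cdot|_r$ on the disk
$|t-t_0|<r$. After replacing $\ell$ by $\log(t/t_0)$, the $f_i$ are analytic on this disk.

Now $\binom{\vartheta}{n}=\frac{t^n}{n!}\big(\frac{d}{dt}\big)^n$, so Cramer's rule gives
$W^{(n)}/W=t^{n-w}g_{n,w}$. Take $n=wp^s$ with $s\geq1$. As $w<p$, we have $[\log_pn]=s$. Letting
$r'\rightarrow r$ in Theorem~\ref{thm:dr}, we obtain
\begin{equation}\label{eq:dr}
\big|p^{sw}W^{(n)}\big|_r\leq|W|_r.
\end{equation}

We compute the left side as $s\rightarrow\infty$. Write $\binom{m+x}{n}=\sum_lc_l(m,n)x^l$. Setting
$\ell=0$, the last row of $W^{(n)}$ has entries
$$\sum_{l\leq i}\ \sum_{m\geq0}u_{i-l,m}\,c_l(m,n)\,t^m.$$
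We have the identities
$$\binom{m+x}{n}=\sum_{a=0}^{\min(m,n)}\binom{m}{a}\binom{x}{n-a},\qquad
\binom{x}{b}=\pm\frac{x}{b}\prod_{i=1}^{b-1}\Big(1-\frac{x}{i}\Big)\quad(b\geq1).$$
Substitute $x=p^s\xi$. Every factor is a $p$-integral polynomial in $\xi$, because
$i,b\leq n<p^{s+1}$. Hence $|p^{sl}c_l(m,n)|\leq1$, and $p^{sw}c_l(m,n)\rightarrow0$ uniformly in
$m$ when $l<w$.

For fixed $m$, each term with $0<a\leq m$ contains the factor $p^s/(n-a)$, which tends to zero.
So $p^{sw}c_w(m,n)-\epsilon_s\rightarrow0$, where $\epsilon_s$ is the coefficient of $\xi^w$ in
$\binom{p^s\xi}{n}$. Modulo $p$, the only nontrivial factors in the product are those with
$i=p^s,\ldots,(w-1)p^s$. Thus $\epsilon_s\equiv\pm1/w!$ is a unit.

It follows that $p^{sw}$ times the last row differs from $\epsilon_s(0,\ldots,0,u_0)$ by a vector
which tends to zero in $|\cdot|_r$. Therefore $p^{sw}W^{(n)}-\epsilon_su_0W_1\rightarrow0$, and the
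Lemma follows from (\ref{eq:dr}).\qed

\begin{prop}\label{prop:int}
If $\delta(F)<\delta$, then $u_0$ is $\delta$-integral.
\end{prop}

\pf We have $W=\psi^{d(d-1)}W_\partial$, where $W_\partial$ is formed from the basis
(\ref{eq:basis}), and $\partial W_\partial/W_\partial=-g_1$ lies in $\mc{F}\cap K((t))$. By
Section~\ref{sec:mf}, the coefficients of $\vartheta W/W$ are $v$-integral for almost all $v$. For
these $v$ the series $W$ has no zero in $0<|t|<R_v$, since a zero would be a pole of
$\vartheta W/W$.

Let $a,a_1$ be the orders of $W,W_1$ at $t=0$. Discard finitely many more places, so that the two
leading coefficients are units and $p\geq d$. Then $|W|_r=r^a$ and $|W_1|_r\geq r^{a_1}$ for
$r<R_v$. Lemma~\ref{lem:padic} gives $|u_0|_r\leq r^{a-a_1}$. Letting $r\rightarrow R_v$, we may
take
$$r_v=R_v,\qquad C_v=R_v^{-|a-a_1|}.$$
At each of the finitely many remaining places, take $r_v$ slightly smaller than $R_v$, and take
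$C_v=\max(1,|u_0|_{v,r_v})$.\qed

\section{A second cusp}

Cauchy's estimate for the leading coefficient of a $q$-series can be improved by an exponential
factor when the series is polynomial in $z$ at another cusp. Put
$$\gamma_0=\begin{pmatrix}1&0\\N&1\end{pmatrix}\in\G(N).$$

\begin{lem}\label{lem:cusp}
Let $L\geq1$ and $\kappa,M\geq0$ be integers. Suppose that $\Phi=\sum_{n\geq M}a_nt^n$ converges
for $|t|<1$, and that
$$\Phi(\gamma_0z)=(Nz+1)^\kappa\sum_{l=0}^Lz^lP_l(t),$$
where the $P_l$ are holomorphic in $|t|<1$. Let $B$ be the maximum of $|\Phi|$ on the line
$\im z=y_*$, where $y_*=1/(16N^7L^2)$. Then
$$\log|a_M|\leq\log B+\kappa+2-\frac{\pi M}{8N^8L^2}.$$
\end{lem}

\pf Put $A=N^4$ and regard $\Phi$ as a function of $s=z/N$, so that $t=e^{2\pi is}$. Substituting
$z=Nu-1/N$ in the hypothesis gives
$$\Phi\Big(s_0-\frac{1}{Au}\Big)=(N^2u)^\kappa\,Q\big(u,e^{2\pi iu}\big),\qquad s_0=N^{-2}.$$
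Here $Q(X,\xi)$ is a polynomial in $X$ of degree at most $L$, and is holomorphic in $|\xi|<1$. Put
$y_0=1/(16A^2L^2)$ and $B_1=Be^{2\pi My_0}$. The maximum principle gives
\begin{equation}\label{eq:max}
|\Phi/t^M|\leq B_1\qquad\mbox{for }\im s\geq y_0.
\end{equation}

If $u=x+iL$ with $|x|\leq L$, then $\im(-1/Au)\geq1/(2AL)$. Hence
$$\big|Q(u,e^{2\pi iu})\big|\leq B_2:=B_1e^{-\pi M/(AL)}.$$
For each $\xi$ with $|\xi|=e^{-2\pi L}$, there are $L+1$ such points $u$, spaced one apart, with
$e^{2\pi iu}=\xi$. They satisfy $|u|\leq2L$. Lagrange interpolation at these points shows that
$$|Q(X,\xi)|\leq B_2\sum_{a=0}^L\frac{(6L)^L}{a!\,(L-a)!}=B_2\frac{(12L)^L}{L!}\leq33^LB_2
\qquad\mbox{for }|X|\leq4L.$$
By the maximum principle in $\xi$, this remains true for $|\xi|\leq e^{-2\pi L}$.

Now put $y_1=1/(4AL)$, and consider the segment $s=s_0+x+iy_1$, $|x|\leq y_1$. The corresponding
points $u$ satisfy $\im u\geq2L$ and $|u|\leq4L$. So on this segment
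$$|\Phi/t^M|\leq(4LN^2)^\kappa\,33^LB_2\,e^{2\pi My_1}=(4LN^2)^\kappa\,33^LB_1\,e^{-\pi M/(2AL)}.$$
The segment has length $1/(2AL)$, and (\ref{eq:max}) applies on the rest of a period of the line
$\im s=y_1$. As $\log|\Phi/t^M|$ is subharmonic in $t$, we get
$$\log|a_M|\leq\log B_1+\frac{\kappa\log(4LN^2)+L\log33}{2AL}-\frac{\pi M}{4A^2L^2}.$$
The middle term is at most $\kappa+2$, and $\log B_1=\log B+\pi M/(8A^2L^2)$.\qed

\section{Algebraic dependence}

In this section $\rho$ need not be maximally unipotent, and $F$ need not be defined over $K$.

\begin{prop}\label{prop:alg}
There is an absolute constant $c>0$ with the following property. For $w\geq1$ put
$$\epsilon(w,N)=c\,(Nw)^{-25}.$$
If $F$ has depth at most $w$, and $y\in V_F\cap K((t))$ is $\epsilon(w,N)$-integral, then $y$ is
algebraic over $\bb{C}(j,\psi,\psi_1)$.
\end{prop}

\pf Suppose that $y$ is $\delta$-integral and transcendental over this field. Let $n\geq1$, to be
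chosen later, and put $L=(w+2)n$. The $n^3$ series
$$f=\psi^a\psi_1^by^e\qquad(0\leq a,b,e<n)$$
are linearly independent over $\bb{C}(j)$.

Extend each embedding $\sigma$ of $K$ to an automorphism of $\bb{C}$. By Lemma~\ref{lem:ode},
$y^\sigma\circ\gamma_0$ lies in $V_F^\sigma$, so it has degree at most $w$ in $z$. The functions
$\psi\circ\gamma_0$ and $\psi_1\circ\gamma_0$ have degree one. Hence $f^\sigma\circ\gamma_0$ is a
polynomial in $z$ of degree at most $L$, whose coefficients are Laurent series converging for
$0<|t|<1$. Choose $D_0\geq n$ so large that $\Delta^{D_0}$ removes the poles at $t=0$ from all
these coefficients and from all the $f$.

For $D\geq1$, consider the $\nu=n^3(D+1)$ linearly independent power series
$$h=\Delta^{D_0+i}E_4^{3(D-i)}f\qquad(0\leq i\leq D).$$
Let $k_1<\cdots<k_\nu$ be the orders of vanishing of the nonzero elements of their span. The
determinant $\mc{D}$ formed from the coefficients of $t^{k_1},\ldots,t^{k_\nu}$ in the series $h$
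is a nonzero element of $K$. We estimate it at each place. Implied constants are independent of
$D$.

Each $h$ is $y^e$ times an element of $\bb{Z}[[t]]$. So at a finite place, in the notation of
Definition~\ref{defn:int}, we have $|h|_{v,r_v}\leq C_v^n$. Therefore
\begin{equation}\label{eq:fin}
\sum_vn_v\log|\mc{D}|_v\leq\delta\sum_ik_i+O(\nu).
\end{equation}

Now fix $\sigma$, and give the complex span of the $h^\sigma$ the Hermitian product for which they
are orthonormal. This space has an orthonormal basis $\Phi_1,\ldots,\Phi_\nu$ in which $\Phi_i$ has
order exactly $k_i$. Then $|\mc{D}^\sigma|$ is the product of the absolute values of the leading
coefficients of the $\Phi_i$.

Each $\Phi_i$ satisfies the hypothesis of Lemma~\ref{lem:cusp}, with $\kappa=12(D+D_0)$. There is
an absolute constant $c_0\geq1$ such that $|\Delta|$ and $|E_4|^3$ are at most $c_0(\im z)^{-12}$
for $\im z\leq1$. So for $\Phi_i$ we have $\log B\leq D\log(c_0y_*^{-12})+O(\log 2D)$. Putting
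$\Lambda=12+\log(c_0y_*^{-12})$, the Lemma gives
\begin{equation}\label{eq:inf}
\log|\mc{D}^\sigma|\leq\nu D\Lambda+O(\nu\log 2D)-\frac{\pi}{8N^8L^2}\sum_ik_i.
\end{equation}

Assume that $\delta\leq\pi/(16N^8L^2)$. Since $\sum k_i\geq\nu(\nu-1)/2$, the product formula
applied to (\ref{eq:fin}) and (\ref{eq:inf}) yields
$$\frac{\pi(\nu-1)}{32N^8L^2}\leq D\Lambda+O(\log 2D).$$
Divide by $D$ and let $D\rightarrow\infty$. The result is $n^3\leq32N^8L^2\Lambda/\pi$, that is,
$$n\leq\frac{32}{\pi}N^8(w+2)^2\Lambda.$$
But $\Lambda$ is at most an absolute constant times $\log(Nwn)$. So this inequality fails for some
$n$ which is at most an absolute constant times $N^8w^2\log(Nw)$. For that $n$, and a suitable
absolute $c$, we have $\pi/(16N^8L^2)\geq c\,(Nw)^{-25}$. Taking $\delta=\epsilon(w,N)$ gives a
contradiction.\qed

\begin{lem}\label{lem:pv}
Suppose $y\in V_F$ is algebraic over $\bb{C}(j,\psi,\psi_1)$, and let $V$ be the span of its
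$\G(N)$-translates. Then on some subgroup of finite index, the representation afforded by $V$ is
the restriction of a rational representation of $SL(2,\bb{C})$.
\end{lem}

\pf We use differential Galois theory over $(\mc{F},\partial)$, as in \cite[Ch.\ 1]{PS}. The field
$\mc{E}=\mc{F}(\psi,\psi_1,z)$ is generated by the entries of (\ref{eq:P}). It is the
Picard--Vessiot field of the equation with solutions $z\psi,\psi$. Its Galois group fixes
$\det\Psi$ and contains the Zariski dense group $\G(N)$, so it is $SL(2,\bb{C})$.

As $\mc{E}$ is stable under $\G(N)$, all elements of $V$ are algebraic over $\mc{E}$, and so are
their derivatives. By Lemma~\ref{lem:ode}, adjoining them gives a Picard--Vessiot extension
$\mc{E}'$ of $\mc{F}$, which is finite over $\mc{E}$. Its Galois group $\mc{G}$ maps onto
$SL(2,\bb{C})$ with finite kernel. Since $SL(2,\bb{C})$ is simply connected, the identity component
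$\mc{G}^\circ$ maps isomorphically.

Substitution by $\gamma\in\G(N)$ is an element of $\mc{G}$ lying above $\gamma$. Those $\gamma$ for
which it lies in $\mc{G}^\circ$ form a subgroup of finite index, and $\mc{G}^\circ$ acts rationally
on $V$.\qed

\chapter{Vector-Valued Modular Forms with Good Reduction}\label{ch:main}

\section{Arbitrary dimension}

A character of a congruence subgroup is called \textbf{congruence} if its kernel is a congruence
subgroup.

\begin{thm}\label{thm:main}
Let $\G(N)\leq G\leq\G$, and let $\rho:G\rightarrow GL(d,\bb{C})$ be irreducible and maximally
unipotent. Let $F$ be a nonzero vector-valued modular form for $\rho$, of any integral weight,
which is defined over a number field. Then the following hold:
\begin{enumerate}
\item[i)] If $\delta(F)<\epsilon(d,N)$, then $\rho\cong\chi\otimes\Sym^{d-1}$ for a character
$\chi$ of finite order.
\item[ii)] $F$ has good reduction at every finite place if and only if
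$\rho\cong\chi\otimes\Sym^{d-1}$ for a congruence character $\chi$.
\end{enumerate}
\end{thm}

\pf Divide $F$ by a power of $\psi$, and regard it as a form of weight zero for $\G(N)$. Its
components are linearly independent, since $\rho$ is irreducible.

Suppose $\delta(F)<\epsilon(d,N)$. By Proposition~\ref{prop:int}, the series $u_0$ of
(\ref{eq:basis}) is $\epsilon(d,N)$-integral. By Proposition~\ref{prop:alg}, it is algebraic over
$\bb{C}(j,\psi,\psi_1)$. Its translates span $V_F$, because $\rho$ is irreducible on $\G(N)$. So
by Lemma~\ref{lem:pv}, $\rho$ agrees with a rational representation of $SL(2,\bb{C})$ on a subgroup
$G'$ of finite index, which we may take to be normal in $G$.

A power of $T$ acts with a single Jordan block, so this rational representation is $\Sym^{d-1}$.
Choose a basis in which $\rho=\Sym^{d-1}$ on $G'$. For $\gamma\in G$, the matrix
$\Sym^{d-1}(\gamma)^{-1}\rho(\gamma)$ commutes with the irreducible group $\Sym^{d-1}(G')$. It is
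therefore a scalar $\chi(\gamma)$, and $\chi$ is a character trivial on $G'$. This proves $i)$.

For $ii)$, we may now assume that $\rho=\chi\otimes\Sym^{d-1}$, with $\chi$ of finite order $n$.
Note that $\chi(T^N)=1$. Write
\begin{equation}\label{eq:dec}
F=\Sym^{d-1}(\Psi)\,(\phi_0,\ldots,\phi_{d-1})^t.
\end{equation}
Each $\phi_i$ is holomorphic in $\bb{H}$ and transforms under $\G(N)$ by $\chi$. Also
$\phi_i\in\bb{C}((t))$ and $\phi_i^n\in\mc{O}$.

If $\chi$ is congruence, then the $\phi_i$ are congruence modular functions. So each Laurent
series occurring in $F$ is a complex combination of series with integer coefficients. If such a
combination has coefficients in $K$, then it has bounded denominators. Thus $\delta(F)=0$.

Conversely, suppose $\delta(F)=0$. The last component of (\ref{eq:dec}) is fixed by $T^N$, so it is
a nonzero multiple of $u_0$. After rescaling the $\phi_i$, we have
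$$u_0=\sum_{i=0}^{d-1}\phi_i\,\psi^{d-1-i}\psi_1^i.$$
The $\phi_i$ are algebraic over $\bb{C}(j)$, and $j,\psi,\psi_1$ are algebraically independent, so
this expression is unique. Hence the $\phi_i$ are fixed by $\Aut(\bb{C}/K)$ and lie in $K((t))$.

Let $\phi$ be one of them which is nonzero. Each $\phi_i/\phi$ lies in $\mc{F}\cap K((t))$, so
$u_0/\phi$ is a quotient of two series with bounded denominators. Consequently $\phi$ is
meromorphic on $|t|_v<1$ for every $v$. But $\phi^n\in\mc{O}\cap K((t))$ has bounded denominators.
So $\phi$ has no pole in $0<|t|_v<1$, and $|\phi|_{v,r}^n=|\phi^n|_{v,r}$ for $r<1$. Letting
$r\rightarrow1$ shows that $\phi$ has bounded denominators.

By Lemma~\ref{lem:ode}, each conjugate $\phi^\sigma$ is holomorphic in $\bb{H}$. Since
$(\phi^\sigma)^n\in\mc{O}$, it is a modular function for a subgroup of finite index. The traces to
$\bb{Q}$ of the series $\alpha\phi$, $\alpha\in K$, are therefore modular functions of the same
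kind, with rational coefficients and bounded denominators. By \cite[Th.\ 1.0.1]{CDT}, such a
function, holomorphic in $\bb{H}$ and meromorphic at the cusps, is invariant under a congruence
subgroup. As $\phi$ is a linear combination of these traces, $\chi$ is congruence.\qed

In case $i)$ the monodromy is that of a piece of the cohomology of the $(d-1)$st power of the
universal elliptic curve, over a finite cover of $Y(N)$. This is the conclusion predicted by
Bombieri and Dwork. The reducible case is no harder:

\begin{cor}
Let $\rho$ be a maximally unipotent representation of $\G(N)$ of dimension $d$. Let $F$ be a form
for $\rho$ with linearly independent components, defined over a number field. If
$\delta(F)<\epsilon(d,N)$, then each composition factor of $\rho$ has the form
$\chi\otimes\Sym^n$ with $\chi$ of finite order. If $\delta(F)=0$, then each $\chi$ is congruence.
\end{cor}

\pf Assume the weight is zero. The only $T^N$-stable subspaces of $V_F$ are the spaces
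$V_a=\langle f_0,\ldots,f_{a-1}\rangle$. Let $V_b/V_a$ be a composition factor. The
$\partial$-Wronskians of $(f_0,\ldots,f_{a-1},f_i)$, for $a\leq i<b$, are the components of a
nonzero form for $\det V_a\otimes V_b/V_a$. This form is defined over $K$ and has defect at most
$\delta(F)$. Apply Theorem~\ref{thm:main} to it, and use induction on $a$.\qed

\section{Equations with accessory parameters}

Let $D$ be the modular derivative. As in \cite{M,Ma}, an MLDE of order $d$ in weight $k$ is an
equation
$$D^df+M_4D^{d-2}f+\cdots+M_{2d}f=0,$$
where $M_i$ is a holomorphic modular form of weight $i$ for $\G$. The sum of its indicial roots is
$d(k+d-1)/12$. So if all the indicial roots vanish, then $k=1-d$.

One such equation is $(q\,d/dq)^df=0$, by Bol's identity. Its solutions are the components of
$F_0=(z^{d-1},\ldots,z,1)^t$. All the others are obtained by adding cusp forms to the
coefficients:
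\begin{equation}\label{eq:bol}
\Big(q\frac{d}{dq}\Big)^df+\sum_{i=2}^dh_{2i}\,D^{d-i}f=0,
\end{equation}
where $h_{2i}$ is a cusp form of weight $2i$. There are no parameters when $d<6$, and the number
of parameters is asymptotic to $d^2/12$. The first new case is $(q\,d/dq)^6f=\lambda\Delta f$.

\begin{cor}\label{cor:bol}
Suppose the $h_{2i}$ have algebraic coefficients and are not all zero. Then the solutions of
(\ref{eq:bol}), taken with $N=12$, have defect at least $\epsilon(d,12)$. In particular they have
bad reduction at some prime.
\end{cor}

\pf The method of Frobenius gives a basis of the shape (\ref{eq:basis}), in which the $u_i$ are
power series in $q$. So the representation $\rho$ is maximally unipotent, and $\rho(T)$ is itself
unipotent. Recall that a character of $\G$ which is trivial on $T$ is trivial.

Suppose there were an invariant subspace of dimension $a$, with $0<a<d$. Its modular Wronskian
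would be a nonzero holomorphic modular form for $\G$ of weight $a(a-d)<0$, which is impossible.
Thus $\rho$ is irreducible.

If the defect is less than $\epsilon(d,12)$, then Theorem~\ref{thm:main} gives
$\rho\cong\chi\otimes\Sym^{d-1}$. Here $\chi(T)=1$, so $\chi$ is trivial. Arrange the solutions in
a vector $F$ for $\Sym^{d-1}$, and write $F=\sum_{i<d}\phi_iD^iF_0$. The modular Wronskian of $F_0$
is a nonzero constant, so Cramer's rule shows that $\phi_i$ is a holomorphic modular form of weight
$-2i$. Hence $F$ is a constant multiple of $F_0$, and all the $h_{2i}$ vanish.\qed

Taking $G=\G(2)$ gives a statement about arbitrary equations with three singular points.

\begin{cor}
Let $\mc{L}$ be a Fuchsian operator of order $d$ over $K(x)$, whose solutions are holomorphic away
from $0,1,\infty$. Suppose its monodromy is irreducible, and is unipotent with a single Jordan
block at $0$. Suppose also that the series in its formal solutions at $0$ converge for
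$0<|x|_v<|16|_v$, at every finite place $v$. Then the monodromy of $\mc{L}$ is a finite twist of
the $(d-1)$st symmetric power of the monodromy of Legendre's equation.
\end{cor}

\pf Substitute for $x$ the modular function $\lambda(z)$. We have $\lambda=16q^{1/2}u$ with
$u\in1+q^{1/2}\bb{Z}[[q^{1/2}]]$. The solution space is stable under adding a constant to $\log x$,
and $\log u$ converges on every $v$-adic open unit disk. So the solutions are the components of a
form of weight zero for $\G(2)$, with defect zero. Apply Theorem~\ref{thm:main}.\qed

\section{Families over integral modular curves}

Assume $K$ contains the $N$th roots of unity. Let $\mc{Y}(N)$ be the normalization of
$\mathrm{Spec}\,O_K[j]$ in $\mc{F}\cap K((t))$. No primes are inverted here. The compactification
of $\mc{Y}(N)$ is smooth over $O_K$ along the cusps, and its completion along the cusp $\infty$ is
given by $O_K[[t]]$ \cite[Ch.\ 10]{KaM}. The group $\G$ acts on $\mc{Y}(N)$ and permutes the cusps
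transitively.

Let $\mc{X}\rightarrow\mc{Y}(N)$ be smooth and projective, of constant relative dimension, and let
$w\geq1$. Denote by $\rho$ the representation of $\G(N)$ on the complex homology $H_w$ of a fiber.
It is semisimple \cite[4.2.6]{De}. By the monodromy theorem, some power of $\rho(T^N)$ is
unipotent, and its logarithm $\nn$ satisfies $\nn^{w+1}=0$. The family degenerates maximally in
degree $w$ when $\nn^w\neq0$.

\begin{thm}\label{thm:fam}
Let $r$ be the rank of $\nn^w$. On a subgroup of finite index in $\G(N)$ we have
$$\rho\cong(\Sym^w)^{\oplus r}\oplus\rho',$$
where $\nn^w$ vanishes on $\rho'$.
\end{thm}

We are free to enlarge $K$ and to replace $N$ by a multiple, so we assume that $\rho(T^N)$ is
unipotent. Let $\mc{H}$ be the relative de Rham cohomology of degree $w$ over $Y(N)_K$. For a
global section $\omega$ of $\mc{H}$, the periods $\int_c\omega$ over a basis of flat cycles $c$ are
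the components of a form $F_\omega$. This form has weight zero and depth at most $w$; the growth
condition holds because the Gauss--Manin connection is regular singular. The proof of the Theorem
needs two lemmas.

\begin{lem}\label{lem:good}
Every $y\in V_{F_\omega}\cap K((t))$ converges for $0<|t|_v<1$, at every finite place $v$.
\end{lem}

\pf Let $O_v$ be the valuation ring of $K_v$. Over the smooth locus of $\mc{Y}(N)$, the $p$-adic
completion of $\mc{H}$ is a convergent isocrystal \cite[Sec.\ 3]{Og}. That is, its horizontal
sections converge on every residue disk, over any extension field. In particular, $\mc{H}$ and its
dual have generic radius of convergence $1$ at $|t|_v=1$.

The ring $O_v[[t]][1/p]$ is a principal ideal domain. Pull the dual of $\mc{H}$ back to
$O_v((t))[1/p]$, and intersect it with Deligne's canonical lattice at $t=0$. The result is a free
$O_v[[t]][1/p]$-module on which $\vartheta$ acts with nilpotent residue. The transfer theorem of
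Dwork and Christol (\cite[Ch.\ V]{DGS}, \cite[Sec.\ 13.7]{Ke}) says that for such a module, of
generic radius $1$, the power series in a fundamental solution at $t=0$ converge for $|t|_v<1$.

Now let $s_i$ be a basis of formal horizontal sections of the dual, over $K((t))[\ell]$. Then $y$
is a complex combination of the $\langle s_i,\omega\rangle$, and hence a $K$-linear combination of
them. The series occurring in these converge for $0<|t|_v<1$.\qed

\begin{lem}\label{lem:tori}
After enlarging $K$ and $N$, there are flat cycles $c_1,\ldots,c_m$ whose span contains the image
of $\nn^w$, and which have the following property. If $\omega$ is a holomorphic $w$-form on the
fibers, defined over $Y(N)_K$, then $(2\pi i)^{-w}\int_{c_i}\omega$ lies in $K((t))$ and is
$v$-integral for almost all $v$.
\end{lem}

\pf If $w$ exceeds the relative dimension, then $\nn^w=0$ by the hard Lefschetz theorem and there
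is nothing to prove. Otherwise, let $Z$ be a smooth linear section of dimension $w$ of the generic
fiber. Near the cusp, the homology of $Z$ in degree $w$ maps onto $H_w$, compatibly with $\nn$.
After enlarging $K$ and $N$, we may assume that $Z$ has a semistable model at the cusp
\cite{KKMS}. Let $x\in\mc{F}\cap K((t))$ be a local parameter there.

At each point where $w+1$ components of the special fiber meet, there are \'etale coordinates
$z_0,\ldots,z_w$, defined over $K$ after a further extension, with $z_0\cdots z_w=x$. Fixing
$|z_1|,\ldots,|z_w|$ defines a real $w$-torus in the nearby fibers. By Steenbrink's description of
the limit mixed Hodge structure \cite[Ch.\ 11]{PSt}, the top weight quotient of $H^w(Z)$ is
detected by integration over these tori. This quotient is $H^w(Z)/\ker\nn^w$. Dually, the span of
the tori contains the image of $\nn^w$. Let the $c_i$ be their images in $H_w$.

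Near such a point, and for some integer $a$, we have
$$x^a\omega|_Z=h\,\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_w}{z_w},$$
where $h$ is regular. Spreading out the \'etale chart shows that the Taylor coefficients
$h_{n_0,\ldots,n_w}$ of $h$ are all $v$-integral for almost all $v$. The integral of $\omega$ over
the torus is
$$(2\pi i)^w\,x^{-a}\sum_{n\geq0}h_{n,\ldots,n}\,x^n.$$
For almost all $v$, the parameter $x$ is $t$ times a unit of $O_v[[t]]$, and the Lemma follows.\qed

\noindent\textbf{Proof of Theorem~\ref{thm:fam}.}\hspace{.2cm}By the two Lemmas, each series
$(2\pi i)^{-w}\int_{c_i}\omega$ is $\delta$-integral for every $\delta>0$. By
Proposition~\ref{prop:alg}, it is algebraic over $\bb{C}(j,\psi,\psi_1)$. The same is therefore
true of $\int_c\omega$, for every $c$ in the image of $\nn^w$.

Let $V$ be an irreducible summand of $H_w$ on which $\nn^w\neq0$, and choose a nonzero
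$c\in\nn^wV$. In the limit mixed Hodge structure, $H^w/\ker\nn^w$ has type $(w,w)$. So the last
step $F^w$ of the Hodge filtration maps onto it. This quotient is dual to the image of $\nn^w$.
Since $Y(N)_K$ is affine, there is thus a holomorphic $w$-form $\omega$ as in
Lemma~\ref{lem:tori} with $\int_c\omega\neq0$.

Taking periods of $\omega$ identifies $V$ with the span of the translates of $\int_c\omega$. By
Lemma~\ref{lem:pv}, $V$ becomes a sum of representations $\Sym^i$ on a normal subgroup of finite
index. Its isotypic components are stable under $\G(N)$, so only one value of $i$ occurs. That
value is $w$, because $\nn^w\neq0=\nn^{w+1}$ on $V$. Each copy of $\Sym^w$ contributes $1$ to the
rank of $\nn^w$.\qed

\begin{cor}\label{cor:ab}
Let $A$ be an abelian scheme over $\mc{Y}(N)$, and let $r$ be the toric rank of its semistable
reduction at some cusp. Then the geometric generic fiber of $A$ is isogenous to $E^r\times B$,
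where $E$ is the universal elliptic curve and $B$ has potentially good reduction at every cusp. In
particular, $r$ does not depend on the cusp.
\end{cor}

\pf An abelian scheme over a normal Noetherian base is projective, and we may move the cusp to
$\infty$. For $w=1$, the rank of $\nn$ is the toric rank. Pass to a finite cover of $Y(N)$ on which
Theorem~\ref{thm:fam} applies, and let $M$ be the space of homomorphisms of rational local systems
$H_1(E)\rightarrow H_1(A)$. On every sufficiently large cover, $M$ has dimension $r$. So $r$ is the
same for all cusps.

By the theorem of the fixed part \cite[Sec.\ 4.1]{De}, $M$ carries a Hodge structure for which the
injection $H_1(E)\otimes M\rightarrow H_1(A)$ is a morphism of variations of Hodge structure.
Comparing Hodge types shows that $M$ has type $(0,0)$. Its elements therefore come from
homomorphisms of abelian schemes, up to isogeny \cite[4.4.3]{De}. This gives the factor $E^r$. The
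complementary factor has toric rank zero at every cusp.\qed

\end{document}
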